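\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\la}{\mathrm{la}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\risk}{\mathrm{risk}}

\title{Linear Arboricity with a Logarithmic Error Term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Linear Arboricity Conjecture predicts that the edges of a graph of maximum
degree $d$ can be partitioned into $\lceil (d+1)/2\rceil$ linear forests. Lang and
Postle showed that $d/2+O(\sqrt d\log^4 d)$ forests suffice. Christoph,
Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser showed that $d/2+O(\log n)$
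suffice if the graph has $n$ vertices.

We prove that $d/2+O(\log d)$ forests suffice for every graph. For multigraphs of
multiplicity at most $\mu$ our error term is $O(\mu\log(2d/\mu))$. As in the
approach of Cs\'oka, Lippner and Pikhurko to edge-colorings of graphings, we remove
one color class at a time and tolerate one error in each of a family of stars. Our
stars are found adaptively, and the errors are kept from accumulating by a version
of the Lov\'asz Local Lemma for adaptive choices.
\end{abstract}

\section{Introduction}

By the theorem of Vizing~\cite{V}, the edges of a graph of maximum degree $d$ can be
split into $d+1$ matchings. Suppose that a color class is only required to be a
\emph{linear forest}, that is, a union of vertex-disjoint paths. Then it can take
two edges from a vertex, and one expects that about half as many colors are needed.
The least number of linear forests that partition $E(G)$ was introduced by
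Harary~\cite{H}. It is called the \emph{linear arboricity} of $G$ and is denoted by
$\la(G)$.

A $d$-regular graph on $n$ vertices has $dn/2$ edges, while each of its linear
forests has fewer than $n$. Its linear arboricity is therefore at least
$\lceil (d+1)/2\rceil$, and this is believed to be the worst case.

\begin{conjecture}[Akiyama, Exoo and Harary~\cite{AEH}]\label{cj:LAC}
Every graph $G$ of maximum degree $d$ satisfies $\la(G)\le\lceil (d+1)/2\rceil$.
\end{conjecture}

Alon~\cite{A} proved that $\la(G)\le d/2+o(d)$. The error term was lowered to
$O(d^{2/3}\log^{1/3}d)$ by Alon and Spencer~\cite{AS} and to
$O(d^{2/3-\varepsilon})$ by Ferber, Fox and Jain~\cite{FFJ}. The following two
theorems are the best general bounds that we know of in the literature; see
also the recent account in~\cite{DK}.

\begin{theorem}[Lang and Postle~\cite{LP}]\label{th:LP}
Every graph $G$ of maximum degree $d$ satisfies $\la(G)\le d/2+O(\sqrt d\log^4d)$.
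\end{theorem}

\begin{theorem}[Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and
M\"uyesser~\cite{C}]\label{th:C}
Every graph $G$ with $n$ vertices and maximum degree $d$ satisfies
$\la(G)\le d/2+O(\log n)$.
\end{theorem}

The term $\sqrt d$ in Theorem~\ref{th:LP} reflects the fluctuations of the degrees
under random sampling. Theorem~\ref{th:C} gets below it when $n$ is not too large in
terms of $d$, but gives nothing when $d$ is fixed and $n$ grows. For the fractional
relaxation of $\la(G)$, the error term $O(\log d)$ is obtained in~\cite{C}. This left
open whether the same bound holds for $\la(G)$ itself.

We do not settle Conjecture~\ref{cj:LAC}, but we answer this question
affirmatively. The proof also covers multigraphs, for which
A\"it-Djafer~\cite{AD} conjectured the bound $\lceil (d+\mu)/2\rceil$, where $\mu$
is the maximum multiplicity of an edge. Here and below, $\log$ has base~$2$.

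\begin{theorem}\label{th:main}
Let $1\le\mu\le d$ be integers. If $G$ is a multigraph with maximum degree at most
$d$ and multiplicity at most $\mu$, then
\[
 \la(G)\le \frac d2+400\,\mu\log\frac{2d}{\mu}.
\]
In particular, every graph $G$ of maximum degree $d$ satisfies
$\la(G)\le d/2+O(\log d)$.
\end{theorem}

The plan of the proof resembles that of Cs\'oka, Lippner and Pikhurko~\cite{CLP}, who
constructed measurable edge-colorings of graphings. They repeatedly remove a
matching that lowers the maximum degree everywhere except on a sparse set. Their key
idea is to permit one uncovered vertex in the star of each vertex of a sparse but
well-spread set. All other errors can then be eliminated, as one sees by counting
the edges that leave the set of vertices reachable along alternating paths.

We remove linear forests in a similar manner. An error is now an end of a path, and
it moves by the rotations of linear forests that were developed in~\cite{C}. We
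cannot choose the stars in advance, so we find them one by one. In each star there
will be many places for the error, and we have to pick one before we know the next
star. The following notion describes such a sequence of choices.

\begin{definition}\label{df:game}
A \emph{game} on a finite graph $\Gamma$ is a finite rooted tree in which every node
with children carries an offer. An \emph{offer} consists of
\begin{itemize}
\item a clique $Q$ of $\Gamma$,
\item a probability distribution on the children of the node, which are called the
\emph{options},
\item for each option, a \emph{cost function} $c:V(\Gamma)\to\{0,1,2\}$ that
vanishes outside $Q$.
\end{itemize}
A \emph{play} is a path from the root to a leaf. Given a play and
$v\in V(\Gamma)$, let $\cost(v)$ be the sum of $c(v)$ over the options taken, and
let $\risk(v)$ be the sum of the expectations $\EE\,c(v)$ over the offers met.
\end{definition}

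\begin{theorem}\label{th:LLL}
Let every closed neighborhood in $\Gamma$ have at most $m$ vertices. Suppose that a
game on $\Gamma$ satisfies $\risk(v)\le\lambda$ for every play and every vertex $v$.
Then there is a play in which every vertex $v$ has
\[
 \cost(v)\le \log(4m)+2.2\,\lambda .
\]
\end{theorem}

If the offers do not depend on earlier choices, then a bound of this form is a
routine consequence of the Lov\'asz Local Lemma~\cite{EL}. In
Theorem~\ref{th:LLL} an offer may depend on all earlier choices, however distant.
The proof uses the independence polynomial, whose connection with the Local Lemma is
due to Shearer~\cite{Sh} and Scott and Sokal~\cite{SS}. Harvey, Srivastava and
Vondr\'ak~\cite{HSV} used this polynomial as a potential for fixing independent
variables one at a time. We observe that their potential also works for adaptive
offers. A different use of the Local Lemma in games was found by Pegden~\cite{Pe}.

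\begin{remark}
It is essential that each offer lives on a clique. Take $t^t$ vertices, split them
into groups of size $t$, and in each group offer a uniformly random vertex to be
given cost~$1$. Repeat this with the chosen vertices, for $t$ rounds in total. Every
risk is at most~$1$, yet in every play some vertex has cost~$t$.
\end{remark}

After fixing notation in Section~\ref{notation}, we collect the facts that we need
about rotations in Section~\ref{basic}. Section~\ref{induction} states the inductive
step (Theorem~\ref{th:step}) and derives Theorem~\ref{th:main} from it and from
Theorem~\ref{th:LLL}. These two theorems are proved in Sections~\ref{step}
and~\ref{LLL}. In Section~\ref{application} we apply our results to linear forests
whose paths have bounded length.

\section{Some notation}\label{notation}

All multigraphs are finite and have no loops. Let $H=(V,E)$ be a multigraph. Degrees
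count edges with multiplicity, and $\Delta(H)$ is the maximum degree. We write $N(y)$
for the set of neighbors of $y$. For $C\subseteq V$, let $e(y,C)$ be the number of
edges between $y$ and $C$. Thus, if $H$ has multiplicity at most $\mu$, then
$|N(y)\cap C|\ge e(y,C)/\mu$.

The simple graph $H^k$ on $V$ joins two distinct vertices if their distance in $H$ is
at most $k$. The vertices within distance $3$ of a given vertex form a clique
of~$H^6$.

A set $F\subseteq E$ is identified with the spanning subgraph $(V,F)$, and the
neighbors of $y$ in it are its \emph{$F$-neighbors}. Isolated vertices count as paths
of a linear forest, and two parallel edges count as a cycle. A linear forest is
\emph{maximum} if no linear forest of $H$ has more edges. For a linear forest $F$ we
put
\[
 \tau_F(v):=2-\deg_F(v)
\]
and say that $v$ holds $\tau_F(v)$ \emph{tokens}. So each end of a non-trivial path
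holds one token, and an isolated vertex holds two.

The only result that we use without proof is Vizing's theorem~\cite{V}: the edges of
a multigraph $H$ of multiplicity at most $\mu$ can be partitioned into
$\Delta(H)+\mu$ matchings.

\section{Basic properties of rotations}\label{basic}

Rotations of a path go back to P\'osa~\cite{Po}. The version below, in which many
ends move while others are held fixed, is due to Christoph et al.~\cite[Section~2]{C}.
The lemmas of this section and Lemma~\ref{lm:count} adapt their arguments to our
needs, and we give full proofs. Fix a multigraph $H=(V,E)$.

Let $F$ be a maximum linear forest. Suppose that $x,y,z$ are distinct vertices,
$xy\in E\setminus F$, $yz\in F$, and $F':=F+xy-yz$ is a linear forest. The passage
from $F$ to $F'$ is a \emph{rotation} with \emph{source} $x$, \emph{pivot} $y$ and
\emph{target} $z$. The forest $F'$ is again maximum. The rotation moves one token
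from $x$ to $z$ and leaves all other tokens in place.

\begin{lemma}\label{lm:rot}
Let $F$ be a maximum linear forest, let $x$ hold a token, and let $y\in N(x)$ not be
an $F$-neighbor of $x$.
\begin{enumerate}
\item If $x$ and $y$ lie on the same path of $F$, then there is a rotation with
source $x$ and pivot $y$ whose target is the $F$-neighbor of $y$ in the direction
of~$x$.
\item Otherwise $\deg_F(y)=2$, and each $F$-neighbor of $y$ is the target of a
rotation with source $x$ and pivot~$y$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case the path has the form $v_0,v_1,\dots,v_\ell$ with $v_0=x$ and
$v_i=y$ for some $i\ge2$. We replace it by $v_{i-1},\dots,v_0,v_i,\dots,v_\ell$.

In the second case, $\deg_F(y)\le1$ would make $F+xy$ a larger linear forest. After
either edge of $F$ at $y$ is removed, $x$ and $y$ are ends of different paths, so
$xy$ can be added.
\end{proof}

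\begin{definition}\label{df:state}
A \emph{state} is a pair $(F_0,X)$, where $F_0$ is a maximum linear forest and
$X:V\to\{0,1,2\}$ satisfies $X\le\tau_{F_0}$. We think of $X(v)$ as the number of
\emph{fixed} tokens at $v$. A vertex $v$ is \emph{free} in a forest $F$ if
$\tau_F(v)>X(v)$. A rotation of $F$ is \emph{permitted} if its source is free
in~$F$.

Let $\FF$ consist of all forests obtained from $F_0$ by zero or more permitted
rotations. The \emph{reach} of the state is the set $C$ of vertices that are free in
at least one $F\in\FF$. For $F\in\FF$ and $y\in V$, let $f_F(y)$ be the number of
$F$-neighbors of $y$ that lie in~$C$.
\end{definition}

Every $F\in\FF$ satisfies $\tau_F\ge X$. So the target of a permitted rotation of
$F\in\FF$ is free right after it, and both the source and the target lie in $C$. The
pivot therefore exchanges one $F$-neighbor in $C$ for another. It follows that
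\begin{equation}\label{eq:inv}
 \text{a permitted rotation can change $f_F(v)$ only if $v$ is its source or its target.}
\end{equation}
In particular, if $y\notin C$ then $f_F(y)$ is the same for all $F\in\FF$.

\begin{lemma}\label{lm:nbr}
Let $F\in\FF$, let $x$ be free in $F$, and let $y\in N(x)$. Then $f_F(y)\ge1$. If
$f_F(y)=1$, then $\tau_F(x)=1$, and $x$ is the end at which we arrive by leaving $y$
through its unique $F$-neighbor in $C$ and following~$F$.
\end{lemma}

\begin{proof}
If $x$ and $y$ lie on different paths, then $f_F(y)=2$ by Lemma~\ref{lm:rot}.2.
Suppose that they lie on the same path. Then $x$ is an end of a non-trivial path, so
$\tau_F(x)=1$. Let $z$ be the $F$-neighbor of $y$ in the direction of $x$. Either
$z=x$, or $z$ is the target of a permitted rotation by Lemma~\ref{lm:rot}.1. In both
cases $z\in C$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lm:cover}
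If $u,v\in C$ are adjacent in $H$, then $f_{F_0}(u)+f_{F_0}(v)\ge1$.
\end{lemma}

\begin{proof}
Take a shortest sequence $F_0,\dots,F_j$ of permitted rotations such that $u$ or $v$
is free in $F_j$. Say that $u$ is. Lemma~\ref{lm:nbr} gives $f_{F_j}(v)\ge1$, so we
are done if $j=0$.

Let $j\ge1$. Neither vertex is free in $F_0,\dots,F_{j-1}$. Hence $u$ is the target
of the last rotation, and $v$ is neither the source nor the target of any of the
rotations. By~\eqref{eq:inv} we have $f_{F_0}(v)=f_{F_j}(v)\ge1$.
\end{proof}

Given $x\in C$, we can \emph{fix a token at $x$}. This means that we choose
$F_0'\in\FF$ in which $x$ is free and pass to the state $(F_0',X')$, where $X'$ is
obtained from $X$ by adding $1$ at $x$. A vertex that is free with respect to $X'$ is
also free with respect to $X$. So the new family and the new reach satisfy
\begin{equation}\label{eq:mono}
 \FF'\subseteq\FF\qquad\text{and}\qquad C'\subseteq C.
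\end{equation}

Call a vertex $y$ \emph{tight} if $f_F(y)\le1$ for every $F\in\FF$. For example,
every vertex that holds a fixed token is tight. The next lemma says that the star of
a tight vertex has room for only one error, wherever we put it.

\begin{lemma}\label{lm:star}
Let $y$ be tight and let $x\in N(y)\cap C$. After a token is fixed at $x$, the new
reach $C'$ is disjoint from $N(y)$.
\end{lemma}

\begin{proof}
Suppose that $x'\in N(y)$ and $F\in\FF'$ satisfy $\tau_F(x')>X'(x')$. We also have
$\tau_F(x)\ge X'(x)>X(x)$. Thus $F\in\FF$, and both $x$ and $x'$ are free in $F$ with
respect to the old state. Since $y$ is tight, Lemma~\ref{lm:nbr} shows that $x=x'$
and $\tau_F(x)=1$. This contradicts $\tau_F(x)>X'(x)\ge1$.
\end{proof}

\section{The main induction}\label{induction}

Let us first explain where the dependence on $n$ in Theorem~\ref{th:C} comes from. Its
proof removes about $d/2$ random linear forests. When the current degree is $D$, each
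vertex is an end of a path with probability $O(1/D)$. So a vertex is an end
$O(\log d)$ times in expectation, and a union bound over all vertices costs
$O(\log n)$. The usual Local Lemma cannot replace this union bound. A sequence of
rotations may travel arbitrarily far, so a choice at one place can affect the forest
everywhere.

We make no attempt to limit this influence. Instead we arrange that each single
choice is between errors that are close to one another, which is all that
Theorem~\ref{th:LLL} needs. At an error we discard at most two edges, to be colored at
the very end. The inductive step is as follows.

\begin{theorem}\label{th:step}
Let $\mu\ge1$ and $D\ge16\mu$ be integers. Let $H$ be a multigraph with
$\Delta(H)\le D$ and multiplicity at most $\mu$. Then there is a game on $H^6$ in
which every play determines a linear forest $F\subseteq E(H)$ and a set
$R\subseteq E(H)$ such that
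\begin{align}
 \Delta\big(H-(F\cup R)\big)&\le D-2,\label{eq:1}\\
 \deg_R(v)&\le\cost(v)&&\text{for every vertex $v$,}\label{eq:2}\\
 \risk(v)&\le 440\mu/D&&\text{for every vertex $v$.}\label{eq:3}
\end{align}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Put $L:=\log(2d/\mu)$, so that $L\ge1$. If $d<16\mu$, then fewer than $17\mu$
matchings suffice by Vizing's theorem. Assume that $d\ge16\mu$. Let $D_i:=d-2i$ and
let $s$ be the least integer with $D_s<16\mu$. Then $D_s\ge\mu$ and $s\le d/2$.

We build one game on $G^6$. Start with $H_0:=G$. For $i=0,\dots,s-1$, play the game
of Theorem~\ref{th:step} for $H_i$ and $D_i$, let $F_i$ and $R_i$ be its outcome, and
set $H_{i+1}:=H_i-(F_i\cup R_i)$. By~\eqref{eq:1} we have
$\Delta(H_{i+1})\le D_{i+1}$, so we can continue. Formally, the tree of each game is
attached to the corresponding leaf of the previous one. Every clique of $H_i^6$ is a
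clique of $G^6$, so the result is a game on~$G^6$.

We have $2/D_i\le\ln(D_i/D_{i+1})$. By~\eqref{eq:3}, in every play each vertex has
risk at most
\[
 \sum_{i=0}^{s-1}\frac{440\mu}{D_i}\le 220\,\mu\ln\frac d{D_s}
 \le 220\,\mu\ln\frac d\mu\le 152.5\,\mu L .
\]
A closed neighborhood in $G^6$ has at most $1+d+\dots+d^6\le d^7$ vertices. By
Theorem~\ref{th:LLL} there is a play in which every vertex has cost at most
$2+7\log d+336\,\mu L$. Fix such a play.

Let $G'$ consist of the edges outside the linear forests $F_0,\dots,F_{s-1}$. Each of
these edges lies in $H_s$ or in some $R_i$. By~\eqref{eq:2},
\[
 \Delta(G')+\mu\le 17\mu+2+7\log d+336\,\mu L\le 362\,\mu L,
\]
where we used that $\log d=\log(d/\mu)+\log\mu\le\mu L$. By Vizing's theorem, $G'$
splits into at most this many matchings. Together with $F_0,\dots,F_{s-1}$ they give
the required partition.
\end{proof}

\begin{remark}
For $\mu=1$, the order of the bound in~\eqref{eq:3} cannot be improved. If
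$H=K_{D+1}$, then~\eqref{eq:1} forces $R\neq\emptyset$. In a random play the expected
total risk equals the expected total cost, so some vertex has risk at least $2/(D+1)$
in some play. Thus the factor $\log d$ cannot be removed by sharpening
Theorem~\ref{th:step} alone. One would also have to control the structure of the
graphs~$H_i$.
\end{remark}

\section{Proof of Theorem~\ref{th:step}}\label{step}

We fix the tokens of a maximum linear forest of $H=(V,E)$ one at a time. The following
count shows that there is always a suitable place for the next one.

\begin{lemma}\label{lm:count}
Let $(F_0,X)$ be a state whose reach $C$ is non-empty. Then at least one of the
following holds.
\begin{enumerate}
\item Some $x\in C$ satisfies $\deg_H(x)+X(x)<D$.
\item Some tight vertex $y$ satisfies $e(y,C)>D/8$.
\item Some $y\in C$ satisfies $e(y,C)>D/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that all three fail, and write $f:=f_{F_0}$.

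First let $y\notin C$, so that $f_F(y)=f(y)$ for all $F\in\FF$. If $f(y)=0$, then
$e(y,C)=0$ by Lemma~\ref{lm:nbr}. If $f(y)=1$, then $y$ is tight and
$e(y,C)\le D/8$. If $f(y)=2$, then we use $e(y,C)\le D$. In each case
$e(y,C)\le \frac D2 f(y)$.

Next, by Lemma~\ref{lm:cover}, every edge inside $C$ has an endpoint $y$ with
$f(y)\ge1$. Each such $y$ meets at most $D/4$ of these edges. The sum
$\sum_{y\in C}e(y,C)$ counts every edge inside $C$ twice, so it is at most
$\frac D2\sum_{y\in C}f(y)$. Adding the two estimates, we obtain
\begin{equation}\label{eq:count}
 \sum_{x\in C}\deg_H(x)=\sum_{y\in V}e(y,C)\le\frac D2\sum_{y\in V}f(y)
 =\frac D2\sum_{x\in C}\deg_{F_0}(x).
\end{equation}

On the other hand, since the first alternative fails and $D\ge2$, every $x\in C$
satisfies
\[
 \frac D2\deg_{F_0}(x)\le\frac D2\,\big(2-X(x)\big)\le D-X(x)\le\deg_H(x).
\]
The first inequality is strict if $x$ is free in $F_0$. Such a vertex $x\in C$
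exists, because all forests in $\FF$ have the same number of tokens and
$C\neq\emptyset$. This contradicts~\eqref{eq:count}.
\end{proof}

We now describe the game. Every choice that is not made through an offer is made by
an arbitrary deterministic rule.

\paragraph{Charging a vertex:}
Each offer will select a random vertex $x$ and \emph{charge} it. If
$\deg_H(x)\le D-2$, then charging does nothing. Otherwise it \emph{marks} a uniformly
random pair of distinct edges at $x$. An option consists of the outcomes of these
random choices, and its cost $c(v)$ is the number of edges of the marked pair that
contain $v$. Let $R$ be the set of all edges marked during a play. Then~\eqref{eq:2}
holds by definition.

Each offer will have a center $y$ such that every vertex that it can charge is within
distance $2$ of $y$. Its cost functions then vanish outside the set of vertices within
distance $3$ of $y$, which is a clique of~$H^6$.

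\paragraph{Fixing the tokens:}
Start with any maximum linear forest and $X=0$. As long as the current reach $C$ is
non-empty, perform the \emph{first} of the following steps that applies. One of them
does, by Lemma~\ref{lm:count}.
\begin{description}
\item[Step 1.] If some $x\in C$ has $\deg_H(x)+X(x)<D$, fix a token at $x$. Call this
token \emph{harmless}.
\item[Step 2.] If some tight vertex $y$ has $e(y,C)>D/8$, let $A:=N(y)\cap C$. Make
an offer with center $y$ that selects a uniformly random $x\in A$ and charges it. Fix
a token at the selected vertex.
\item[Step 3.] If some $y\in C$ has $e(y,C)>D/4$, fix a token at $y$. Call this token
\emph{provisional}.
\end{description}
Each step fixes one of the at most $2|V|$ tokens, so the procedure ends. At that
moment we have a maximum linear forest $F$ all of whose tokens are fixed.

Every set $A$ used in Step~2 has more than $D/(8\mu)$ vertices. It lies in the reach
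before the step and, by Lemma~\ref{lm:star}, is disjoint from the reach after it.
By~\eqref{eq:mono}, the sets $A$ that occur in one play are pairwise disjoint.

\paragraph{Moving the provisional tokens:}
We had no choice about the positions of the provisional tokens, so we now move each of
them once. Let $y_1,\dots,y_q$ be these positions, in the order in which Step~3 was
performed. A vertex occurs at most twice in this list. Let $C_t$ be the reach just
before the $t$-th application of Step~3, let $C_{q+1}:=\emptyset$, and put
\[
 B_t:=N(y_t)\cap(C_t\setminus C_{t+1}),\qquad t=1,\dots,q .
\]
These sets are pairwise disjoint by~\eqref{eq:mono}.

Once $y_t$ holds a fixed token, it is tight in every later state. Step~3 is performed
only when Step~2 does not apply, so $e(y_t,C_{t+1})\le D/8$. Since
$e(y_t,C_t)>D/4$, we conclude that $|B_t|>D/(8\mu)\ge2$.

For $t=1,\dots,q$ we update the current forest $F$ as follows. The $t$-th provisional
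token is still at $y_t$, so $y_t$ has at most one $F$-neighbor. Let $B_t'$ be $B_t$
without this neighbor. Then
\[
 |B_t'|\ge|B_t|/2>D/(16\mu).
\]
For each $b\in B_t'$, use Lemma~\ref{lm:rot} to choose a rotation of $F$ with source
$y_t$ and pivot $b$, and denote its target by $z(b)$. Make an offer with center $y_t$
that selects a uniformly random $b\in B_t'$ and charges $z(b)$. Perform the selected
rotation, which carries the token from $y_t$ to $z(b)$. The forest remains maximum.

After these $q$ offers the game ends, and its outcome is the current forest $F$
together with~$R$.

\paragraph{Checking~\eqref{eq:1}:}
Let $v$ be a vertex. We may assume that $\deg_H(v)\ge D-1$. If $v$ was charged at some
point, then two of its edges lie in $R$, and we are done.

Otherwise all tokens of the final forest at $v$ are harmless. Let their number be $a$.
We claim that $a\le D-\deg_H(v)$. This is clear if $a=0$. If $a\ge1$, then just before
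the last of them was fixed we had $X(v)\ge a-1$ and $\deg_H(v)+X(v)<D$, which gives
the claim. Therefore
\[
 \deg_H(v)-\deg_F(v)=\deg_H(v)-2+a\le D-2 .
\]

\paragraph{Checking~\eqref{eq:3}:}
Fix a play. For a vertex $x$, let $\pi(x)$ be the sum, over the offers met in this
play, of the probability that the offer charges $x$. The sets $A$ are pairwise
disjoint, so the offers of Step~2 contribute at most $8\mu/D$ to~$\pi(x)$.

Consider the remaining offers. A pair $(t,b)$ with $b\in B_t'$ contributes to
$\pi(x)$ only if $z(b)=x$, and then it contributes at most $16\mu/D$. In this case $b$
is an $F$-neighbor of $x$ at the time of the offer for $y_t$. Distinct pairs $(t,b)$
have distinct vertices $b$, because the sets $B_t$ are disjoint. So it is enough to
count the vertices that are ever $F$-neighbors of $x$ while the provisional tokens
are being moved. Initially there are at most two. The vertex $x$ gains a new one only
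as the source of a performed rotation, which happens at most twice, or as its pivot,
which happens at most once. Thus there are at most five such vertices, and
\[
 \pi(x)\le\frac{8\mu}D+5\cdot\frac{16\mu}D=\frac{88\mu}D .
\]

When $x$ is charged, it receives cost at most $2$, and each edge at $x$ is marked with
probability at most $2/(D-1)$. Summing over the at most $D$ edges $vx$ at a vertex
$v$, we get
\[
 \risk(v)\le 2\pi(v)+\frac2{D-1}\sum_{vx\in E}\pi(x)
 \le\Big(2+\frac{2D}{D-1}\Big)\frac{88\mu}D\le\frac{440\mu}D .
\]
This proves Theorem~\ref{th:step}.\qed

\section{Proof of Theorem~\ref{th:LLL}}\label{LLL}

Let $V:=V(\Gamma)$ and let $\Gamma[v]$ denote the closed neighborhood of $v$. For
$p\in[0,\infty)^V$ and $S\subseteq V$, define
\[
 Z_S(p):=\sum_{I}(-1)^{|I|}\prod_{v\in I}p_v ,
\]
where $I$ ranges over the independent sets of $\Gamma$ contained in $S$, including
the empty set. Splitting the sum according to whether $I$ contains $v$, we have
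\begin{equation}\label{eq:rec}
 Z_S(p)=Z_{S\setminus\{v\}}(p)-p_v\,Z_{S\setminus\Gamma[v]}(p),\qquad v\in S .
\end{equation}
Call $p$ \emph{safe} if $Z_S(p)>0$ for all $S\subseteq V$. Taking $S=\{v\}$ shows
that every entry of a safe vector is less than~$1$. The first lemma is the standard
inductive proof of the Local Lemma, written for the polynomials~$Z_S$.

\begin{lemma}\label{lm:start}
The vector $p$ with all entries equal to $1/(4m)$ is safe.
\end{lemma}

\begin{proof}
We have $Z_\emptyset=1$. We show by induction on $|S|$ that
$Z_S\ge(1-\frac1{2m})Z_{S\setminus\{v\}}>0$ for all $v\in S$. The set
$S\setminus\Gamma[v]$ is obtained from $S\setminus\{v\}$ by removing at most $m-1$
vertices. So the inductive assumption gives
\[
 Z_{S\setminus\{v\}}\ge\Big(1-\frac1{2m}\Big)^{m-1}Z_{S\setminus\Gamma[v]}
 \ge\frac12\,Z_{S\setminus\Gamma[v]}>0 .
\]
Now apply~\eqref{eq:rec}.
\end{proof}

\begin{lemma}\label{lm:safe}
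Let $p$ be safe and let $Q$ be a clique of $\Gamma$. Let $p'$ be a random vector in
$[0,\infty)^V$ with finitely many outcomes. Suppose that $p'_v=p_v$ for all
$v\notin Q$ and $\EE\,p'_v\le p_v$ for all $v\in Q$. Then some outcome of $p'$ is
safe.
\end{lemma}

\begin{proof}
An independent set meets $Q$ in at most one vertex, and $Q\subseteq\Gamma[v]$ for
$v\in Q$. So every vector $r$ that agrees with $p$ outside $Q$ satisfies
\[
 Z_V(r)=Z_{V\setminus Q}(p)-\sum_{v\in Q}r_v\,Z_{V\setminus\Gamma[v]}(p).
\]
The right-hand side is an affine function of $r$. It is non-increasing in each
coordinate, since $p$ is safe. Hence $\EE\,Z_V(p')\ge Z_V(p)>0$, and we can fix an
outcome $p'$ with $Z_V(p')>0$. By affinity, $Z_V$ is positive on the whole segment from
$p$ to~$p'$.

Suppose that $p'$ is not safe. Let $r$ be the first point of this segment that is not
safe. By continuity, $Z_S(r)\ge0$ for all $S$, and $Z_T(r)=0$ for some $T$. Now
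\eqref{eq:rec} shows that $Z_S(r)$ cannot increase when a vertex is added to $S$. Thus
$Z_V(r)\le Z_T(r)=0$, a contradiction.
\end{proof}

We construct the required play starting from the root. At each node, let $\cost(v)$
and $\risk(v)$ refer to the part of the play made so far, and put
\[
 p_v:=\frac1{4m}\,2^{\cost(v)}\exp\Big(-\frac32\,\risk(v)\Big).
\]
At the root this vector is safe by Lemma~\ref{lm:start}.

Suppose that it is safe at a node that carries an offer with clique $Q$. A random
option, with cost function $c$, changes $p_v$ to
\[
 p_v'=p_v\,2^{c(v)}\exp\Big(-\frac32\,\EE\,c(v)\Big).
\]
This equals $p_v$ if $v\notin Q$. Since $2^j\le1+\frac32j$ for $j\in\{0,1,2\}$, we have
$\EE\,2^{c(v)}\le\exp(\frac32\,\EE\,c(v))$, and so $\EE\,p'_v\le p_v$. By
Lemma~\ref{lm:safe}, some option keeps the vector safe, and we take it.

When we arrive at a leaf, we have $p_v<1$ and $\risk(v)\le\lambda$ for every $v$.
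Therefore
\[
 \cost(v)\le\log(4m)+\tfrac32\,\lambda\log e\le\log(4m)+2.2\,\lambda,
\]
as required.\qed

\section{An application}\label{application}

Habib and P\'eroche~\cite{HP} introduced the \emph{linear $k$-arboricity} $\la_k(G)$,
the least number of linear forests that partition $E(G)$ and whose paths have at most
$k$ edges. Such a forest on $n$ vertices has at most $kn/(k+1)$ edges. So every
$d$-regular graph $G$ satisfies
\begin{equation}\label{eq:lower}
 \la_k(G)\ge\frac d2+\frac d{2k}.
\end{equation}
Alon, Teague and Wormald~\cite{ATW} showed that the second term is asymptotically
correct when $k$ is at most a small power of $d$. The next theorem shows that its order
is correct for all $k\le d/\log d$.

\begin{theorem}\label{th:k}
Let $1\le k\le d$. Every graph $G$ with $\Delta(G)\le d$ satisfies
\[
 \la_k(G)\le\frac d2+\frac{5d}k+410\log(2d).
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{th:main}, we can partition $E(G)$ into at most $d/2+400\log(2d)$
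linear forests. Let $\ell:=\lceil k/2\rceil$. Cut each of their paths into consecutive
\emph{blocks} of $\ell$ edges, followed by a remainder of fewer than $\ell$ edges. If
one edge is deleted from each block, then all remaining paths have at most
$2\ell-2\le k$ edges.

Let $\Gamma$ join two vertices if they lie in a common block. Each vertex lies in at
most $d$ blocks, so each closed neighborhood has at most $1+d\ell\le2d^2$ vertices.
For each block in turn, make an offer that deletes a uniformly random edge of the block
and gives cost $1$ to both its endpoints. Every vertex has risk at most
$d/\ell\le2d/k$.

By Theorem~\ref{th:LLL}, the deleted edges can be chosen so that they form a graph of
maximum degree at most $\log(8d^2)+4.4\,d/k$. By Vizing's theorem, this graph splits
into at most $4\log(2d)+5d/k$ matchings. We add them to the shortened forests.
\end{proof}

Together with~\eqref{eq:lower}, this shows that for $k\le d/\log d$ the largest linear
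$k$-arboricity of a graph of maximum degree $d$ is $d/2+\Theta(d/k)$.

\end{document}
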